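\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amscd,hyperref}

\newcommand{\bq}{\mathbb Q}\newcommand{\bz}{\mathbb Z}\newcommand{\br}{\mathbb R}
\newcommand{\bc}{\mathbb C}\newcommand{\bF}{\mathbb F}\newcommand{\bT}{\mathbb T}
\newcommand{\bH}{\mathbb H}\newcommand{\co}{\mathcal O}\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}\newcommand{\cB}{\mathcal B}\newcommand{\cX}{\mathcal X}
\newcommand{\ft}{\mathfrak t}\newcommand{\fl}{\mathfrak l}\newcommand{\fp}{\mathfrak p}
\newcommand{\Nm}{\mathbf N}\newcommand{\ep}{\epsilon}\newcommand{\Det}{\mathrm{det}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\ev}{ev}\DeclareMathOperator{\eu}{eu}
\DeclareMathOperator{\Eis}{Eis}\DeclareMathOperator{\CT}{CT}\DeclareMathOperator{\Eul}{Eul}
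\DeclareMathOperator{\Sel}{Sel}\DeclareMathOperator{\Fr}{Fr}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{The Iwasawa main conjecture for Dedekind Zeta functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a number field and $p$ an odd prime unramified in $F$. By Borel's theorem, the leading coefficient of $\zeta_F$ at $1-n$ defines an element in the determinant of the \'etale cohomology of $\bq_p(n)$ for every $n\geq2$. We prove that these elements are the specializations of a single basis of the determinant of cyclotomic Iwasawa cohomology: exactly if $F$ is totally imaginary, and up to roots of unity in general. This constructs the $p$-adic Zeta function of $F$ and proves its main conjecture, with no hypothesis on the signature or the Galois group of $F$. The proof evaluates an intersection number on an $S$-arithmetic quotient of $\GL_N/F$ in three different ways.
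\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
We prove the cyclotomic main conjecture for the Dedekind Zeta function of an arbitrary number field $F$, at every odd prime not dividing the discriminant. Constructing the $p$-adic Zeta function is part of the problem, because $\zeta_F$ has no critical values unless $F$ is totally real. We begin with the quantities that are to be interpolated.

\subsection{Borel's zeta elements}
Let $\co$ be the ring of integers of $F$, let $\Sigma=\Hom(F,\bc)$, and let $p$ be an odd prime. For $n\geq2$ the Chern characters to Deligne cohomology and to \'etale cohomology are isomorphisms
\[K_{2n-1}(\co)_\br\simeq\bigl(\br(n-1)^\Sigma\bigr)^+,\qquad K_{2n-1}(\co)_{\bq_p}\simeq H^1(\co[1/p],\bq_p(n)),\]
and $H^2(\co[1/p],\bq_p(n))=0$ \cite{Bo74,Bu,So}. Put $\Eul(n)=\prod_{\fp\mid p}(1-\Nm\fp^{n-1})$. By \cite{Bo77} there is an element
\[z_{F,n}\in\Det_\bq K_{2n-1}(\co)_\bq\otimes\Det_\bq^{-1}\bigl(\bq(n-1)^\Sigma\bigr)^+\]
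which the first isomorphism sends to $\Eul(n)\,\zeta_F^*(1-n)$. Through the second we regard it as an element of $\Delta_F(n)\otimes\bq$, where
\[\Delta_F(n)=\Det_{\bz_p}^{-1}R\Gamma(\co[1/p],\bz_p(n))\otimes\Det_{\bz_p}^{-1}\bigl(\bz_p(n-1)^\Sigma\bigr)^+.\]
The $p$-part of the Tamagawa number conjecture \cite{BK} for $\zeta_F$ at $1-n$ says that $z_{F,n}$ is a basis of $\Delta_F(n)$ \cite[\S1]{HK}. Flach, Krause and Morin proved that the conjecture at $1-n$ is equivalent to the conjecture at $n$ \cite[Cor.~1.1.1]{FKM}. Their theorem is local, and it leaves a global question. Apart from the class number formula, the cases they can deduce are those where a main conjecture is available: abelian fields, and critical values of totally real fields \cite[Cor.~1.1.2]{FKM}.

\subsection{The main conjecture}
Let $\Lambda=\bz_p[[\bz_p^\times]]$ and write $f\mapsto f(n)$ for the specialization $[x]\mapsto x^n$. The ring $\Lambda$ is the product of its branches $\Lambda_j$, $j\in\bz/(p-1)$, where $f(n)$ factors through $\Lambda_n$. Let $\bT$ be $\Lambda$ with Galois action through the cyclotomic character, and put
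\[\Delta_F=\Det_\Lambda^{-1}R\Gamma(\co[1/p],\bT)\otimes\Det_\Lambda^{-1}\bigl(\bT(-1)^\Sigma\bigr)^+.\]
This invertible module specializes to $\Delta_F(n)$. Kato \cite{Ka} and Perrin-Riou \cite{PR} predicted that it has a basis which specializes to the zeta elements. This is our main result.

\begin{theorem}[The main conjecture]\label{main}
Let $F$ be a number field and $p$ an odd prime unramified in $F$.
\begin{enumerate}
\item[a)] If $F$ is totally imaginary, there is a unique $\Lambda$-basis $z_F$ of $\Delta_F$ with
\[z_F(n)=z_{F,n}\quad\text{for all }n\geq2.\]
\item[b)] For any $F$ there is a $\Lambda$-basis $z_F$ of $\Delta_F$ such that $z_F(n)/z_{F,n}$ is a root of unity of $2$-power order for all $n\geq2$.
\end{enumerate}
\end{theorem}
\begin{proof} See \S\ref{imaginary} for a) and \S\ref{real} for b). \end{proof}

Part a) contains the Kummer congruences $z_{F,n}\equiv z_{F,n'}\bmod p^k$ for $n\equiv n'\bmod(p-1)p^{k-1}$. In the language of characteristic ideals the theorem reads as follows.

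\begin{corollary}
Let $j\not\equiv0\bmod p-1$ and $\mathbf H^i=H^i(\co[1/p],\bT)\otimes\Lambda_j$. Let $\varrho=r_1+r_2$ for odd $j$ and $\varrho=r_2$ for even $j$. Then $\mathbf H^1$ is free of rank $\varrho$. After trivializing the second factor of $\Delta_F$ we have $z_F\in\bigwedge^\varrho\mathbf H^1$ and
\[\mathrm{char}\Bigl(\bigl(\textstyle\bigwedge^\varrho\mathbf H^1\bigr)/\Lambda_jz_F\Bigr)=\mathrm{char}(\mathbf H^2).\]
\end{corollary}
\begin{proof}
On this branch the cohomology is computed by free modules in degrees $1$ and $2$. So $\mathbf H^1$ is reflexive, hence free. The module $\mathbf H^2$ is torsion because it has finite specializations. The inverse determinant is therefore $\mathrm{char}(\mathbf H^2)\cdot\bigwedge^\varrho\mathbf H^1$.
\end{proof}

\begin{corollary}
For $F$ and $p$ as in Theorem \ref{main}, the $p$-part of the Tamagawa number conjecture for $\zeta_F$ holds at every integer.
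\end{corollary}
\begin{proof}
At negative integers, specialize Theorem \ref{main}. At $0$ and $1$ this is the class number formula. The remaining integers follow from \cite[Cor.~1.1.1]{FKM}.
\end{proof}

\begin{remark}[Previous work]
For abelian $F$ the theorem is known \cite{MW,HW,HK,BG}, and we use that case. For totally real $F$ and even $j$ it is the main conjecture proved by Wiles \cite{Wi}, which we do not use. Main conjectures for abelian extensions of imaginary quadratic fields are due to Rubin \cite{Ru} and Johnson-Leung and Kings \cite{JLK}; see also \cite{Zh} for complex cubic fields. Over general number fields, Burns, Kurihara and Sano formulated a higher rank main conjecture \cite{BKS1} and generalized Kummer congruences \cite{BKS2} in terms of conjectural Stark elements.
\end{remark}

\begin{remark}[Scope]
We do not treat $p=2$ or ramified $p$, and we have not removed the roots of unity in b). The conjecture in \cite{Ka} also prescribes the values of $z_F$ at integers $n\leq1$ and at twists by characters of finite order. We prove nothing about these values. The twists involve Stark's conjecture.
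\end{remark}

\subsection{Intersection numbers}
Let $F$ be totally imaginary of degree $2r\geq4$, with $s$ primes above $p$. Fix an unramified prime $\ft$ of $F$ of degree one whose norm $t$ is odd and topologically generates $\bz_p^\times$. Put $\tau=1-t^{-1}[t]\in\Lambda$, so that $\tau(n)=1-t^{n-1}$. Choose any basis $z^0$ of $\Delta_F$ and write
\[z_{F,n}=u_F(n)\,z^0(n).\]
We must show that the function $u_F$ comes from a unit of $\Lambda$. Let $\ep=(\ep_1,\dots,\ep_m)$ be variables. Call a polynomial \emph{unimodular} if its coefficients generate the unit ideal.

\begin{theorem}\label{three}
For every sufficiently large $m$ there are polynomials $D,\theta\in\Lambda[\ep]$, with $D$ unimodular, and nonzero polynomials $I_N\in\bq_p[\ep]$ for $N\geq1$, with $I_1\in\bz_p[\ep]$, such that the following hold.
\begin{enumerate}
\item[a)] (Volume) For $n\geq2$ there is $c_n\in\bq^\times$, depending only on $n,r,m$, with
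\[\Eul(n)\,I_n/I_{n-1}=c_n\,t^{n-1}\,\tau(n)^{s-1}\,u_F(n)\,D(n).\]
\item[b)] (Fixed points) $I_{p-1}$ lies in $\bz_p[\ep]$ and is unimodular.
\item[c)] (Boundary) For $n\geq2$, with a sign depending only on $n,r,m$,
\[\Eul(n)\,I_n/I_{n-1}=\pm\,t^{2n-2}(t-1)^{-1}\,\theta(n).\]
\item[d)] (Trivial zero) $\theta=\tau^{s-1}\theta^*$ with $\theta^*\in\Lambda[\ep]$, and $\theta^*(1)$ is unimodular.
\end{enumerate}
\end{theorem}
\begin{proof}
Part a) is Cor.~\ref{volumecor}, part b) is Thm.~\ref{smith}, part c) is Thm.~\ref{stokes} together with \eqref{euler}, and part d) is Prop.~\ref{trivialzero}.
\end{proof}

The polynomial $I_N$ is an integral of Chern classes over an $S$-arithmetic quotient of $\GL_N$. Its value at $\ep=0$ is a $p$-adic realization of the volume $\prod_{j\leq N}\zeta_F^*(1-j)$. This volume is usually very divisible by $p$. The variables $\ep$ remove the divisibility by deforming the unramified condition at $m$ auxiliary primes. The Chern classes of highest weight combine into the Euler class of a supersingular abelian variety, and that class is the coboundary of an Eisenstein class. Stokes' formula then gives c). Comparing a) and c) shows that $c_nu_F(n)$ is an Iwasawa function, and b) and d) show that it is a unit.

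\begin{remark}[Sources of the method]
The volume computation is Borel's \cite{Bo77}. Venkatesh \cite[\S5]{Ve} related classes pulled back from $\GL_N(\bF_q)$ to Soul\'e's regulators. The variables $\ep$ interpolate between the unramified and the transverse conditions of Kolyvagin systems \cite{MR}, and we take limits of auxiliary primes as in \cite{Sw}. The use of elements of order $p$ in arithmetic groups to study Zeta values goes back to Serre and Brown \cite{Br}. Our Eisenstein class is a variant of the equivariant polylogarithms of \cite{BKL,Ki,KS}. The cocycles with values in Schwartz functions, and their application to trivial zeros, come from \cite{Sp,DS}.
\end{remark}

\subsection{Organisation of this article}
Section \ref{galois} chooses the auxiliary primes and defines $D$. Section \ref{intersection} defines $I_N$ and compares it with the volume. Section \ref{fixed} computes $I_{p-1}$ modulo $p$. Section \ref{eisenstein} constructs the Eisenstein class and $\theta$. Theorem \ref{main} is deduced in Section \ref{zeta}.

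\subsection{Conventions}
We fix $\overline\bq\subset\bc$ and trivialize $\bz_p(1)$ by $(e^{2\pi i/p^k})_k$. The residue field at a prime $w$ is $\bF_w$.

In Sections \ref{galois}--\ref{eisenstein} we keep the hypotheses of Theorem \ref{three}. We fix embeddings $\iota_1,\dots,\iota_r$ representing the infinite places. They identify $F_\br$ with $\bc^r$ and trivialize the second factor of $\Delta_F$. We work over
\[R=\bz/p^k,\qquad\Lambda_k=R[(\bz/p^k)^\times]\qquad(k\geq2).\]
The auxiliary primes other than $\ft$ depend on $k$, which we suppress from the notation. Limits are taken along a fixed nonprincipal ultrafilter on the set of $k$. Thus elements of $R$ or $\Lambda_k$ have limits in $\bz_p$ or $\Lambda$, and so do matrices of bounded size and modules with boundedly many generators.

We write $x\approx y$ if $x-y$ is killed by a nonzero integer independent of $k$. For elements of $R$ this implies that the limits agree. Unless the sign is irrelevant, $\pm$ denotes a sign depending only on $r$, $m$ and the ranks involved. Cohomology of locally profinite groups is smooth cohomology.

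\section{Auxiliary primes and Galois cohomology}\label{galois}

\subsection{The choice of primes}
The primes $\fp_1,\dots,\fp_s$ above $p$ are totally ramified in $F(\mu_{p^\infty})$, whose Galois group over $F$ is $\bz_p^\times$. Put $L=F(\mu_p)$ and $G_\infty=\Gal(\overline\bq/F(\mu_{p^\infty}))$. Let $E_S$ be the torsion free group of units of $\co[1/S]$ which are $1$ modulo $\ft$. Let $H^1_\ft\subset H^1$ consist of the classes trivial at $\ft$. Define
\[\log_i=\frac{\log_p\circ\,\Nm_{F_{\fp_i}/\bq_p}}{\log_pt}:F_{\fp_i}^\times\to\bz_p.\]

Call a prime $w\neq\ft$ \emph{split} if $\Nm w\equiv1\bmod p^k$. For such $w$ we choose a place of $\overline\bq$ above $w$ and a Frobenius element $\Fr_w$. The module $\Hom(F_w^\times,R)$ is free on the valuation $a_w$ and the map $b_w$ which evaluates Kummer cocycles at $\Fr_w$. For $M=R(j)$ or $\bT\otimes\Lambda_k$ we have $H^1(F_w,M)=F_w^\times\otimes M(-1)$. So $a_w$ and $b_w$ define functionals on $H^1(F_w,M)$ and on $H^1(F,M)$.

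Choose a prime number $\ell\nmid2pt$ whose Frobenius is complex conjugation in a Galois extension of $\bq$ containing $\mu_{p^k}$ and the Hilbert class field of $F$. Then
\[\ell\co=\fl_1\cdots\fl_r,\qquad\fl_i=(\pi_i),\]
where each $\fl_i$ is split and has degree two. The places above the $\fl_i$ will be specified in \S\ref{construction}. This choice plays no role before then.

Put $W_1=\co^\times\otimes\bq_p$ and $W_j=H^1(\co[1/p],\bq_p(j))$ for $j\geq2$. The dimension $\rho_j$ of $W_j$ is $r-1$ for $j=1$ and $r$ otherwise. In particular it is positive. Given an ordered set $Q$ of $m$ split primes, we index the variables $\ep$ by $Q$ and put
\[\lambda_q=a_q+\ep_qb_q.\]

\begin{prop}\label{primes}
For every large $m$ one can choose, for all $k$, a set $Q$ of $m$ split primes not dividing $\ell$ with the following properties.
\begin{enumerate}
\item[a)] The ray class groups modulo $\ft$ of $\co_L[1/Q]$ and $\co[1/Q]$ are trivial.
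\item[b)] For $q\in Q$ and $j\geq1$, the limit of $b_q$ is nonzero on $W_j$.
\item[c)] Each of the following families of functionals is jointly injective over $\bF_p(\ep)$:
\begin{enumerate}
\item[(i)] $b_{\fl_1},\dots,b_{\fl_r}$ and the $\lambda_q$, on $H^1_\ft(\co[1/pQ],\bF_p(j))$, for $2\leq j\leq p-1$;
\item[(ii)] $b_{\fl_1},\dots,b_{\fl_{r-1}}$ and the $\lambda_q$, on $E_Q/p$;
\item[(iii)] $b_{\fl_1},\dots,b_{\fl_r}$, $\log_2,\dots,\log_s$ and the $\lambda_q$, on $E_{pQ}/p$.
\end{enumerate}
\end{enumerate}
\end{prop}
\begin{proof}
Call $\sigma\in G_\infty$ generic if evaluation at $\sigma$ is nonzero on every $W_j$. Restriction to $G_\infty$ is injective on $W_j$. So the nongeneric elements lie in countably many closed subgroups of infinite index, and there is a compact set $\Omega$ of generic elements of Haar measure $>2/3$. The ray class field of $L$ modulo $\ft$ is disjoint over $L$ from $F(\mu_{p^\infty})$. Hence finitely many generic elements generate its Galois group, and we add these to $\Omega$.

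We choose each $q$ by Chebotarev's theorem, so that $\Fr_q$ agrees with an element of $\Omega$ on a large finite extension which exhausts $\overline\bq$ as $k\to\infty$. This gives b). Using the generators just chosen gives a) for $L$. It follows for $F$ because the norm on ray class groups is onto.

To each case of c) attach the following Selmer structure on $\bF_p(j)$, with $j=1$ in (ii) and (iii). The condition is trivial at $\ft$ and at the $\fl_i$ which occur, and unramified at the other primes not above $p$. Above $p$ there is no condition in (i), and the unit condition in (ii). In (iii) there is no condition at $\fp_1$, and the condition at $\fp_i$ is $\ker(\log_i)$ for $i\geq2$. For the Selmer group and its dual, the Greenberg--Wiles formula gives $\dim\Sel-\dim\Sel^*$ as
\[2r-r-r,\qquad 2r-r-(r-1)-1,\qquad(2r+1)-r-r-1\]
respectively. The terms come from $p$, from $\infty$, from $\ell$, and from the global invariants together with $\ft$. Thus $\dim\Sel=\dim\Sel^*$. This number is at most $\dim H^1(\co[1/p],\bF_p(j))$.

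The only classes in any $H^1(F,\bF_p(j))$ which die on $G_\infty$ are the multiples of the cyclotomic character of order $p$. That character is nontrivial at $\ft$ and ramified at $\fp_1$, so it lies in none of our Selmer groups or their duals. Given nonzero classes in $\Sel$ and $\Sel^*$, the set of $\sigma\in G_\infty$ at which both are nonzero has measure $\geq1-2/p\geq1/3$. Hence it meets $\Omega$. By induction we find a set $B$ of $\dim\Sel$ primes such that $(b_q)_{q\in B}$ is bijective on both $\Sel$ and $\Sel^*$.

By global duality, dropping the conditions at $B$ does not enlarge $\Sel$. So for any $Q\supset B$ the family in c) is injective if $\lambda_q$ is replaced by $b_q$ for $q\in B$ and by $a_q$ for $q\notin B$. Injectivity is an open condition on $(\mathbb P^1)^Q$, which proves c). The number of primes used is bounded independently of $k$, and more can be added at will.
\end{proof}

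\subsection{The polynomial $D$}
Let $\widetilde W_j$ be the rationalized limit of $H^1(\co[1/pQ],R(j))$ for $j\geq2$, and of $E_Q\otimes R$ for $j=1$. Since $H^2(\co[1/p],\bz_p(j))$ and the ray class group are finite, we have exact sequences
\[0\to W_j\to\widetilde W_j\xrightarrow{(a_q)}\bq_p^m\to0.\]
They identify $\Det\,W_j$ with $\Det\,\widetilde W_j$. For $y\in\Det\,W_j$ put
\[[y]=\bigl\langle y,\ b_{\fl_1}\wedge\dots\wedge b_{\fl_{\rho_j}}\wedge\textstyle\bigwedge_{q\in Q}\lambda_q\bigr\rangle\in\bq_p[\ep].\]

\begin{prop}\label{Dprop}
There is a unimodular $D\in\Lambda[\ep]$ such that for $n\geq2$
\[D(n)=(1-t^n)\,\tau(n)^{1-s}\,[z^0(n)].\]
Moreover, $H^1(\co[1/pQ],R(n))$ receives a map from a free $R$-module whose kernel and cokernel are bounded independently of $k$.
\end{prop}
\begin{proof}
Let $Y_Q$ be the fibre of
\[R\Gamma(\co[1/pQ],\bT)\to R\Gamma(\bF_\ft,\bT)\oplus\bigoplus_{i=2}^sH^2(F_{\fp_i},\bT)[-2].\]
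The target is $\Lambda/(1-[t])[-1]\oplus(\Lambda/\tau)^{s-1}[-2]$. Hence $z^0$ determines a basis $y$ of $\Det^{-1}Y_\emptyset$ with $y(n)=(1-t^n)\tau(n)^{1-s}z^0(n)$.

On each branch, $Y_Q\otimes^L\bF_p$ has no $H^0$ by the choice of $\ft$, and no $H^3$ by Poitou--Tate duality. The same is true for $Y_\emptyset$. The Euler characteristic formula gives $h^1-h^2=r$. On a branch $j\not\equiv1$, the group $H^1$ is the space in Prop.~\ref{primes} c)(i). On the branch $j\equiv1$ it is the kernel of $\log_2,\dots,\log_s$ on $E_{pQ}/p$. Here we use Prop.~\ref{primes} a), and the fact that the Bockstein map for $\tau$ is cup product with the cyclotomic logarithm. In both cases the $r+m$ functionals $b_{\fl_i},\lambda_q$ are jointly injective on $H^1$. Thus $h^1\leq r+m$ and $h^2\leq m$.

Now consider the localization triangle
\[Y_\emptyset\otimes^L\Lambda_k\to Y_Q\otimes^L\Lambda_k\to\Lambda_k^m[-1]\oplus\Lambda_k^m[-2].\]
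The group $H^2$ of the middle term surjects onto $\Lambda_k^m$ and has at most $m$ generators, so it equals $\Lambda_k^m$. Hence $\mathcal H_k=H^1(Y_Q\otimes^L\Lambda_k)$ is free of rank $r+m$ and commutes with base change. This gives the last assertion. Furthermore $Y_\emptyset\otimes^L\Lambda_k$ is represented by $(a_q):\mathcal H_k\to\Lambda_k^m$. In the limit we obtain a free $\Lambda$-module $\mathcal H$ with $\Det\,\mathcal H=\Lambda y$, whose rational specializations are the $\widetilde W_n$. Let $D$ be the determinant of $(b_{\fl_i},\lambda_q)$ on $\mathcal H$ with respect to $y$. It is unimodular by the injectivity just noted.
\end{proof}

\section{Intersection numbers on arithmetic quotients}\label{intersection}

\subsection{The trace}\label{tracesec}
Fix $N\geq1$. Put $F_Q=\prod_{q\in Q}F_q$ and
\[G=\GL_N(F_Q),\qquad\Gamma=\Gamma_N=\ker\bigl(\GL_N(\co[1/Q])\to\GL_N(\bF_\ft)\bigr).\]
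The group $\Gamma$ is torsion free. The space $\cX=\GL_N(\bc)^r/U(N)^r\br_{>0}$ has dimension $d=rN^2-1$, and we fix an orientation of it. For a compact open subgroup $J\subset G$ let $X_J=\Gamma\backslash(\cX\times G/J)$. Let $\widehat X_J$ be its reductive Borel--Serre compactification (see \cite{Zu}). The stratum of a parabolic with blocks $N_1,\dots,N_i$ has dimension
\begin{equation}\label{strata}r(N_1^2+\dots+N_i^2)-i.\end{equation}
For $J=\prod_q\GL_N(\co_q)$ we write $X$ and $\widehat X$. By Prop.~\ref{primes} a) and strong approximation, $X$ is the adelic locally symmetric space of principal level $\ft$. So it does not depend on $k$.

Taking colimits over $J$ of $R\Gamma_c(X_J,R)\to R\Gamma(\widehat X_J,R)\to R\Gamma(X_J,R)$ gives complexes of smooth $G$-modules
\[\cC_c\to\widehat\cC\to\cC.\]
Shapiro's lemma gives $R\Hom_G(\mathcal M,\cC)=R\Hom_\Gamma(\mathcal M,R)$ for smooth $\mathcal M$. The stabilizers in $J$ of points of $\varprojlim\widehat X_{J'}$ are unipotent, hence of pro-order prime to $p$. Therefore $R\Gamma(J,\widehat\cC)=R\Gamma(\widehat X_J,R)$. The same argument with level at a prime $w\notin Q$ not dividing $p\ft$ shows that cohomology classes of $\GL_N(\bF_w)$ define classes in $H^*(G,\widehat\cC)$.

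Let $\cB$ be the product of the extended buildings at the $q\in Q$. The simplices of the factor at $q$ are the chains of lattices $\mathcal L_0\supsetneq\dots\supsetneq\mathcal L_i\supseteq q\mathcal L_0$. Put
\[\St=C_c^*(\cB,R),\qquad\bH^i(\mathcal M)=\Hom_G(\St,\mathcal M[i]),\]
with $\Hom$ taken in the derived category. The complex $\St$ is quasi-isomorphic to the Steinberg module placed in degree $Nm$ \cite{BS}. The centre of $G$ acts trivially on that module.

The complex $R\Hom_G(\St,\mathcal M)$ is built from the $R\Gamma(J_\sigma,\mathcal M)[\dim\sigma]$ by corestriction maps. Here $\sigma$ runs over the orbits of cells and $J_\sigma$ is the stabilizer. This has two consequences. First, let $Z$ be a closed union of strata, with cochain complex $\widehat\cC(Z)$ in the tower. Then for any smooth module $\mathcal M$
\begin{equation}\label{vanish}\bH^i(\mathcal M\otimes\widehat\cC(Z))=0\quad\text{for }i>\dim Z.\end{equation}
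Second, $\bH^d(\widehat\cC)$ is the quotient of $H^d(\widehat X,R)$ by differences of transfers. Transfers preserve integrals, so integration over $\widehat X$ induces a map
\[\tr:\bH^d(\widehat\cC)\to R.\]
Let $\nu^0\in\bH^0(R)$ be the sum over the vertices of $\cB$. Then $\tr(x\nu^0)=\int_{\widehat X}x$ for $x\in H^d(G,\widehat\cC)$.

\begin{lemma}\label{degree}
Let $x\in H^i(G,\widehat\cC)$ with $i\leq2N$, and let $x'\in\bH^{d-i}(\widehat\cC)$. If $x$ vanishes in $H^i(\Gamma,R)$, then $\tr(xx')=0$.
\end{lemma}
\begin{proof}
For $N=1$ there is no boundary. Otherwise the boundary has dimension $d-2r(N-1)-1$, which is less than $d-i$ because $r\geq2$. By \eqref{vanish}, $x'$ lifts to $\cC_c$, and $\cC_c$ is a module over $\cC$.
\end{proof}

\subsection{Chern classes and Steinberg classes}
Let $w$ be split. The \'etale Chern classes \cite{So} of the standard representation lie in
\[H^{2j}\bigl(\GL_N(F_w),R\Gamma(F_w,R(j))\bigr).\]
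To obtain them in smooth cohomology, use the rings of continuous $F_w$-valued functions on powers of the group. Their local rings are henselian with residue field $F_w$. Restriction to a geometric point gives classes $c_{j,w}$ of degree $2j$ with coefficients in $R$. Since $R$ is self-injective, any $\lambda:F_w^\times\to R$ defines a morphism $R\Gamma(F_w,R(j))\to R[-1]$. Hence it defines a class $x_j^\lambda$ of degree $2j-1$.

For $w\in Q$ these are classes on $G$. For $w\notin Q$ we use only $c_{j,w}$ and $x_j^{b_w}$, regarded as classes on $\GL_N(\bF_w)$. In both cases we obtain elements of $H^*(G,\widehat\cC)$. On $\Gamma$ they all come from the Chern classes over $\co[1/pQ]$, which implies the following.
\begin{enumerate}
\item[(C1)] On $\Gamma$, a linear combination of classes $x_j^\lambda$ depends only on the corresponding functional on $H^1(\co[1/pQ],R(j))$. For $j=1$ it depends only on the functional on $E_Q$, because $x_1^\lambda=\lambda\circ\Det$.
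\item[(C2)] On $\Gamma$, the class $c_{j,w}$ is Galois invariant, so it is killed by $t^j-1$.
\end{enumerate}

The cohomology of the diagonal torus of $\GL_N(F_w)$ is the exterior algebra on $a_i,b_i$ over the polynomial ring in the Chern roots $\gamma_1,\dots,\gamma_N$. Here $\lambda_i$ denotes $\lambda$ applied to the $i$-th entry. If $\sigma_j$ is the $j$-th elementary symmetric function, Whitney's formula gives
\begin{equation}\label{whitney}x_j^\lambda=\sum_i\frac{\partial\sigma_j}{\partial\gamma_i}\,\lambda_i.\end{equation}
The determinant $\mathrm{Vd}$ of the matrix $(\partial\sigma_j/\partial\gamma_i)$ is the Vandermonde determinant. It is not a zero divisor.

Let $P=MU$ be a parabolic of $G$. The quotient $\cB/U$ is the extended building of $M$. Indices of open subgroups in compact subgroups of $U$ that occur as stabilizers are products of powers of the $\Nm q$, so they equal $1$ in $R$. Hence the exact functor of $U$-coinvariants takes $\St$ to the corresponding complex $\St_M$. It defines constant terms $\nu\mapsto\nu_M$, which are transitive. For the diagonal torus $T$ we have $\St_T\simeq R[-Nm]$, oriented so that $\nu_T^0=\prod_{q,i}a_{q,i}$.

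\begin{prop}[Steinberg classes]\label{steinberg}
Put $\xi=\prod_{q\in Q}\prod_{i=1}^N\lambda_{q,i}$.
\begin{enumerate}
\item[a)] The kernel of $\nu\mapsto\nu_T$ on $\bH^*(R)$ is killed by $N!^m$. The same holds for a Levi subgroup, with coefficients in any smooth module on which it acts through an abelian quotient.
\item[b)] There is $\nu_N\in\bH^0(R)[\ep]$ with $(\nu_N)_T=N!^m\xi$ and $\nu_N|_{\ep=0}=N!^m\nu^0$.
\item[c)] We have $x_j^{\lambda_q}\nu_N=0$ for all $j$ and $q$. The class $\bigl(\prod_{j=1}^Nx_j^{b_q}\bigr)\nu_N$ is independent of $\ep_q$.
\end{enumerate}
\end{prop}
\begin{proof}
The modulus character of the Borel subgroup $B$ is trivial in $R$. So there is an invariant integral $\Ind_B^GR\to R$. We normalize it so that the constant function $1$ has integral equal to the number of flags over $\prod_q\bF_q$, which is $N!^m$ in $R$. Frobenius reciprocity followed by this integral sends $\eta\in H^*(T,R)$ to a class $\nu(\eta)\in\bH^*(R)$. We have $\nu(\nu_T)=N!^m\nu$. This proves a), and the variant is proved in the same way.

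Put $\nu_N=\nu(\xi)$. The map $\eta\mapsto\nu(\eta)$ is linear over $H^*(G,R)$. By \eqref{whitney} we have $x_j^{\lambda_q}\xi=0$ and $\prod_jx_j^{b_q}=\mathrm{Vd}\prod_ib_{q,i}$. This gives c).

It follows that $(\nu_N)_T$ is killed by all the $x_j^{\lambda_q}$. By Cramer's rule it is killed by all the $\lambda_{q,i}$. Having degree $Nm$, it equals $c(\ep)\xi$ for a polynomial $c$. The second half of c) shows that $c$ is constant. At $\ep=0$ we have $\xi=\nu^0_T$, so $\nu_N=N!^m\nu^0$ there and $c=N!^m$.
\end{proof}

\begin{definition}[The intersection numbers]
Put
\[x^{(N)}=\prod_{j=1}^N\prod_{i=1}^{\rho_j}x_j^{b_{\fl_i}},\qquad I_N=N!^{-m}\lim\tr\bigl(x^{(N)}\nu_N\bigr)\in\bq_p[\ep].\]
The degree of $x^{(N)}$ is $r\sum_j(2j-1)-1=d$.
\end{definition}

\subsection{Comparison with the volume}
Let $y_j\in\Det\,W_j$ be the image of the rational element whose regulator is $\zeta_F^*(1-j)$. For $j=1$ we use the Dirichlet regulator. For $j\geq2$ we have $z_{F,j}=\Eul(j)y_j$.

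\begin{theorem}\label{volume}
There is $c\in\bq^\times$, depending only on $N,r,m$, such that
\[I_N=c\,|\GL_N(\bF_\ft)|\prod_{j=1}^N[y_j].\]
\end{theorem}
\begin{proof}
Choose finitely many split primes $w\notin Q$, including the $\fl_i$, such that the limits of the $b_w$ span $W_j^*$ for all $j\leq N$. Together with the $a_q$ and $b_q$ they span $\widetilde W_j^*$. Consider
\[N!^{-m}\lim\tr\Bigl(\prod_{j=1}^N\prod_{i=1}^{\rho_j}x_j^{f_{ji}}\cdot\nu_N\Bigr),\]
where the $f_{ji}$ are formal linear combinations of these functionals. For each $j$ this is alternating in the $f_{ji}$. The modules defining $\widetilde W_j$ are free up to bounded error, by Prop.~\ref{Dprop}. So any linear relation in $\widetilde W_j^*$ is, up to a scalar, a limit of relations which hold exactly at level $k$. By (C1) and Lemma \ref{degree}, our expression respects such relations. It therefore defines a tensor
\[\Phi\in\Bigl(\bigotimes_{j=1}^N\textstyle\bigwedge^{\rho_j}\widetilde W_j\Bigr)[\ep].\]

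By Prop.~\ref{steinberg} c), $\Phi$ is killed by contracting any one factor with any $\lambda_q$. The $\lambda_q$ are independent over $\bq_p(\ep)$, and $\dim\widetilde W_j=\rho_j+m$. Hence
\[\Phi=c(\ep)\bigotimes_jy_j(\ep),\]
where $c(\ep)$ is a rational function and $y_j(\ep)$ is the contraction of $y_j$ with $\bigwedge_q\lambda_q$. Now contract every factor with $b_q$. The left side becomes independent of $\ep_q$ by Prop.~\ref{steinberg} c). Each $y_j(\ep)$ becomes independent of $\ep_q$, and it remains nonzero by Prop.~\ref{primes} b). So $c(\ep)$ is constant.

We compute this constant at $\ep=0$, where $\Phi$ is given by integration over the fixed space $\widehat X$. The classes $x_j^{b_w}$ have limits in $H^{2j-1}(\widehat X,\bz_p)$. By (C2) and Whitney's formula, such a limit restricts rationally on $X$ to a primitive stable class. It is the class attached to the functional $\pm(j-1)!\,b_w\circ\mathrm{ch}$ on $K_{2j-1}(\co)$. Thus all primitive stable classes of degree $\leq2N-1$ lift to $\widehat X$ over $\bq_p$, and hence over $\bq$. The proof of Lemma \ref{degree} shows that the integral of a product of such lifts does not depend on the lifts. So $\Phi|_{\ep=0}$ is a rational tensor, and we may compute it over $\br$.

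Over $\br$, the primitive class given by the regulator at $\iota_i$ is represented by a universal invariant form, and the product of these forms is a universal invariant volume form \cite{Bo77,Bu}. Invariant forms are bounded. By Zucker's theorem \cite{Zu}, the forms of class $L^\beta$ resolve the constant sheaf on $\widehat X$ for all large finite $\beta$. So the intersection number is the integral of that volume form over $X$. By the Minkowski--Siegel formula, this integral is a universal nonzero multiple of
\[|\GL_N(\bF_\ft)|\cdot|\mathrm{disc}\,F|^{N^2/2}\,\zeta_F^*(1)\,\zeta_F(2)\cdots\zeta_F(N).\]
Since $\sum_j(j-\frac12)=N^2/2$, the functional equation turns this into a universal multiple of $|\GL_N(\bF_\ft)|\prod_j\zeta_F^*(1-j)$. Here universal means depending only on $N$ and $r$. The resulting constant is rational because the $y_j$ are. Evaluating $\Phi$ on the $b_{\fl_i}$ gives the theorem.
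\end{proof}

\begin{corollary}\label{volumecor}
All $I_N$ are nonzero, $I_1$ is integral, and Theorem \ref{three} a) holds.
\end{corollary}
\begin{proof}
We have $[y_1]\neq0$ by Prop.~\ref{primes} c)(ii), and $[y_j]\neq0$ for $j\geq2$ by Prop.~\ref{Dprop}. The integrality of $I_1$ is clear from its definition. For the formula, combine Thm.~\ref{volume} and Prop.~\ref{Dprop} with $|\GL_n(\bF_\ft)|/|\GL_{n-1}(\bF_\ft)|=t^{n-1}(t^n-1)$.
\end{proof}

\section{Fixed points in rank $p-1$}\label{fixed}

\subsection{Localization at a root of unity}
In rank $p-1$ a group of order $p$ acts on the arithmetic quotient, and its fixed locus is a single compact torus.

\begin{theorem}\label{smith}
The polynomial $I_{p-1}$ lies in $\bz_p[\ep]$ and is unimodular.
\end{theorem}
\begin{proof}
Let $N=p-1$, so that $N!$ is a unit. We reduce all classes modulo $p$ and show that $\tr(x^{(N)}\nu_N)\neq0$ for every $k$. Let $\zeta$ generate $\mu_p$. As $p$ is unramified in $F$, we may identify $\co^N$ with $\co[\zeta]=\co_L$. The group $C=\langle\zeta\rangle$ normalizes $\Gamma$ and acts on the $\widehat X_J$, commuting with $G$. The class $x^{(N)}\nu_N$ is $C$-equivariant. Since $\widehat H^0(C,\bF_p)=\bF_p$, its trace can be computed in Tate cohomology.

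Put $Z=\Gamma\backslash(\cX\times\cB)$. By Poincar\'e duality, $R\Hom_G(\St,\cC_c)[d]$ and $R\Hom_G(\St,\cC)[d]$ are the ordinary and the Borel--Moore chain complexes of $Z$. The trace is the augmentation, and our class is $x^{(N)}\cap([\cX]\times\nu_N)$. The element $\zeta$ acts irreducibly on $\bF_\ft^N$, so it fixes no $\Gamma$-conjugacy class of proper parabolics. Hence $C$ acts freely on all boundaries, and $\cC_c$, $\widehat\cC$ and $\cC$ give the same Tate cohomology. By the localization theorem this is the Tate cohomology of the chains on $Z^C$.

The components of $Z^C$ correspond to the $\Gamma$-conjugacy classes of elements of order $p$ in $\Gamma\zeta$. Such an element makes $\co[1/Q]^N$ an invertible $\co_L[1/Q]$-module with a generator modulo $\ft$. By Prop.~\ref{primes} a) there is only one class. The eigenvalues of $\zeta$ are distinct modulo each $q$. So $\cB^\zeta$ is the apartment $\mathcal A$ of the split torus $T=(L\otimes_FF_Q)^\times$. Therefore
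\[Z^C=E\backslash(\cX^\zeta\times\mathcal A),\]
where $E$ is the group of units of $\co_L[1/Q]$ which are $1$ modulo $\ft$. This is a torus of dimension $(r+m)N-1$.

We now work in $\widehat H^*(C)\otimes H^*(E)$. We have $[\cX]=\upsilon_1[\cX^\zeta]$, where $\upsilon_1$ is the inverse of the Euler class of the normal bundle. That bundle is a sum of nontrivial characters of $C$, so $\upsilon_1$ restricts to a unit on $C$.

On $T$, the class $\nu_N$ is the composite of the Jacquet projection $\St\to\St_T$ with $N!^m\xi$. Restriction of cochains to $\mathcal A$ is a second $T$-map $\St\to\St_T$, namely the class $[\mathcal A]$. Its kernel consists of free $C$-modules. So in Tate cohomology the Jacquet projection equals $\upsilon_2[\mathcal A]$ for some $\upsilon_2$ of degree zero. The two maps agree on the characteristic function of a top dimensional cell of $\mathcal A$. This function is $C$-invariant and maps to a generator of the cohomology of $\St_T$. Hence $\upsilon_2$ restricts to $1$ on $C$. We obtain
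\[\tr(x^{(N)}\nu_N)=\pm N!^m\int_{Z^C}\upsilon_1\upsilon_2\,x^{(N)}\xi.\]

For $i\in\bF_p^\times$ let $g_i\in\Gal(L/F)$ send $\zeta$ to $\zeta^i$. On $C\times E$ the Chern roots at a prime $\fl\mid\ell$ are the $i\gamma$, where $\gamma$ generates $H^2(C)$. The classes $a_w$ and $b_w$ vanish on $C$ because $k\geq2$. Since $\prod_{i'\neq i}(1+i'Y)=\sum_{j=1}^N(-iY)^{j-1}$, formula \eqref{whitney} gives
\[x_j^{b_\fl}=(-\gamma)^{j-1}\sum_ii^{j-1}\,b_\fl\circ g_i.\]
Thus $x^{(N)}\xi$ is a unit times a class of top degree on $E$. Only the restrictions of $\upsilon_1$ and $\upsilon_2$ to $C$ then matter, and the trace is a unit times the determinant of $(r+m)N-1$ functionals on $E/p$.

The functional in $x_j^{b_\fl}$ is supported on the eigenspace where $g_i$ acts by $i^{1-j}$, and there it equals $-b_\fl$. The span of the $\lambda_q\circ g_i$ decomposes in the same way. For $2\leq j\leq p-1$ this eigenspace embeds in $H^1_\ft(\co[1/pQ],\bF_p(j))$ by Kummer theory. For $j=1$ it is $E_Q/p$. The determinant is therefore nonzero by Prop.~\ref{primes} c)(i) and (ii).
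\end{proof}

\section{The supersingular Eisenstein class}\label{eisenstein}

\subsection{Construction}\label{construction}
The field $F$ splits the quaternion algebra ramified at $\ell$ and $\infty$. It therefore embeds in the endomorphism algebra of the $r$-th power of a supersingular elliptic curve over $\overline\bF_\ell$. After an isogeny we obtain a supersingular abelian variety $A$ of dimension $r$ with an action of $\co$. Its Tate modules away from $\ell$ are free of rank one. Its $\ell$-divisible group is a product of one dimensional formal $\co_{\fl_i}$-modules of height one. In particular the $\pi_i$ are purely inseparable.

Trivialize $R(1)$ over $\overline\bF_\ell$. The Lie algebra of $A$ gives embeddings $\bF_{\fl_i}\to\overline\bF_\ell$, and hence trivializations of $R(1)$ over the $\bF_{\fl_i}$. Choose the places above the $\fl_i$ so that they induce the same trivializations. Let $S$ consist of $Q$, $\ft$ and the primes above $p$, and choose generators of the Tate modules at $S$. The norm $\co_p^\times\to\bz_p^\times$ is onto, where $\co_p=\co\otimes\bz_p$. So we may arrange that the class of a point in
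\[H^{2r}(A,R)=H^{2r}(\co_p,R)=H^{2r}(F_\br/\co,R)\]
has integral $1$.

Let $V$ be a free $\co$-module of rank $N$ and put $A_V=A\otimes_\co V$. Let $\widetilde A_V$ be the inverse limit of $A_V$ under multiplication by the elements of $\co$ which are units outside $S\ell$. Then $R\Gamma(\widetilde A_V,R)=R$. Let $\Pi\simeq\bz^r$ be the group generated by the $\pi_i$. The discrete group
\[H_V=\GL(V[1/S])\times\Pi\]
acts on $\widetilde A_V$.

The rational Tate module $V_S=V\otimes F_S$ is a union of closed profinite subschemes of $\widetilde A_V$. By purity, the colimit of the cohomology with supports in these subschemes is $\cS(V_S)[-2rN]$. Here $\cS$ denotes locally constant $R$-valued functions with compact support. The inseparable degrees are $1$ in $R$, so the action of $H_V$ on $\cS(V_S)$ is the natural one. Restricting to the strict localization at the origin gives an $H_V$-equivariant square
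\begin{equation}\label{square}
\begin{CD}\cS(V_S)[-2rN]@>>>R\Gamma(\widetilde A_V,R)\\@V\ev VV@VV\simeq V\\R[-2rN]@>\eu>>R.\end{CD}
\end{equation}
Here $\ev$ is evaluation at $0$, and $\eu\in H^{2rN}(H_V,R)$ is the Euler class.

The top row is also equivariant for translation by $V_\ft=V\otimes F_\ft$. As a discrete group, $V_\ft$ has no higher homology with coefficients in smooth $R$-modules. Pass to the fibre of the map to derived $V_\ft$-coinvariants. This sends $R\Gamma(\widetilde A_V,R)$ to $0$. It sends $\cS(V_S)$ to the kernel $\cS^0(V_S)$ of integration over $V_\ft$.

\begin{definition}[The Eisenstein class]
Let $\Eis_V$ be the resulting nullhomotopy of $\eu\circ\ev$ on $\cS^0(V_S)$. It is a cochain of $H_V$ of degree $2rN-1$, with values in the dual of $\cS^0(V_S)$, and
\[d\Eis_V=\eu\cdot\ev.\]
On $\cS^{00}(V_S)=\cS^0(V_S)\cap\ker(\ev)$ it is a cohomology class.
\end{definition}

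\begin{lemma}[The Euler class]\label{eulerclass}
Let $\alpha_i\in H^1(\Pi,R)$ be the basis dual to the $\pi_i$. There are $\beta_i\in H^1(\Pi,R)$ such that $\eu$ is the pullback from $\GL_N(\co/\ell)\times\Pi$ of
\[\eu_\ell=\prod_{i=1}^r\Bigl(c_{N,\fl_i}\pm\bigl(x_N^{b_{\fl_i}}+c_{N-1,\fl_i}\,\beta_i\bigr)\alpha_i\Bigr).\]
\end{lemma}
\begin{proof}
By purity, cohomology with support in the origin is unchanged by completion, and it is the tensor product of the contributions of the $r$ factors of the formal group. So $\eu$ is a product of $r$ classes.

The $i$-th formal module comes from the Lubin--Tate group over $\bF_{\fl_i}$ on which $\pi_i$ is the Frobenius endomorphism. Tensoring with $V$ gives a power series ring over $\bF_{\fl_i}$ in $N$ variables. It carries an action of $\GL(V[1/S])$ and of the $\pi_j$ with $j\neq i$. On the \'etale site, the Frobenius endomorphism is canonically inverse to the arithmetic Frobenius. So the $i$-th class is the equivariant self-intersection of the closed point over $\bF_{\fl_i}$, with $\pi_i$ identified with the geometric Frobenius. This is the top Chern class of the tangent space, which is $V/\fl_i$ twisted by a character of $\Pi$. The first Chern class of that character has the form $\pm\beta_i\alpha_i$. The $j$-th Chern class of $V/\fl_i$ is $c_{j,\fl_i}\pm x_j^{b_{\fl_i}}\alpha_i$. The formula follows since $\alpha_i^2=0$.
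\end{proof}

We fix a homotopy between $\eu$ and $\eu_\ell$ on $H_V$.

\subsection{The constant term}
Write $V=V_1\oplus V_2$ with $V_i=\co^{N_i}\neq0$, and let $P=MU$ be the stabilizer of $V_1$. Put
\[h=\dim U(F_\br)=2rN_1N_2,\qquad H_P=P(\co[1/Q\ft])\times\Pi,\]
and define $H_M$ in the same way. Let $R(\delta)=H^h(U(\co_p),R)$, trivialized by the fundamental class of $U(F_\br)/U(\co)$. For a smooth $U(F_{Q\ft})$-module $\mathcal M$, the homology of $U(\co[1/Q\ft])$ is $\mathcal M_U\otimes H_*(U(\co_p),R)$. This is because compact subgroups of $U(F_{Q\ft})$ have pro-order prime to $p$. So for $H_M$-modules $\mathcal M'$ there is a fibre integral
\[\textstyle\int_U:\Ext^i_{H_P}(\mathcal M,\mathcal M')\to\Ext^{i-h}_{H_M}(\mathcal M_U,\mathcal M'(\delta)).\]
It extends to the cone of the inflation map from $H_M$.

The order of $U(\co/\ell)$ is prime to $p$, so the restriction of $\eu_\ell\cdot\ev$ to $H_P$ is canonically inflated from $H_M$. We may therefore apply $\int_U$ to the cochain $\phi\mapsto\Eis_V(1_{V\otimes\co_p}\otimes\phi)$. This gives
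\[\CT\in\Ext_{H_M}^{2rN-1-h}\bigl(\cS^0(V_{Q\ft})_U,R(\delta)\bigr).\]
We normalize Haar measures to give the integral lattices volume $1$.

\begin{prop}\label{constant}
If $N_2>1$, then $\CT\approx0$. If $N_2=1$, then
\[\CT(\phi)\approx\pm\Eis_{V_2}\Bigl(\Nm^{N-1}1_{\co_p}\otimes\textstyle\int_{V_1}\phi\Bigr).\]
\end{prop}
\begin{proof}
The function $\Nm^{N-1}$ vanishes at $0$, so the right side is a cohomology class. It transforms by $\delta$, by the product formula. We first show that the assertions hold exactly on $\cS^{00}$.

The projection $f:\widetilde A_V\to\widetilde A_{V_2}$ is locally acyclic and satisfies $Rf_*R=R$. Enlarging supports from $V_S$ to $f^{-1}(V_{2,S})$ therefore gives a morphism from the square \eqref{square} for $V$ to the square for $V_2$. It is $H_P$-equivariant, and on the top rows it commutes with translation by $V_\ft$. So it induces a map
\[\mathrm{cl}:\cS^{00}(V_S)\to\cS^{00}(V_{2,S})[2rN_1]\quad\text{with}\quad\Eis_V=\Eis_{V_2}\circ\,\mathrm{cl}.\]
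The class $\Eis_{V_2}$ is inflated from $H_M$, so $\CT=\pm\Eis_{V_2}\circ\int_U\mathrm{cl}$. Now $\int_U\mathrm{cl}$ is an $\Ext$ class between modules, of degree $2rN_1-h$. If $N_2>1$ this degree is negative and the class is zero.

If $N_2=1$, then $\int_U\mathrm{cl}$ is a homomorphism. We compute the function it attaches to $1_{V\otimes\co_p}\otimes\phi$ at a point $y\in V_{2,S}$. The value is zero unless $y_p\in\co_p$. The fibre $f^{-1}(y)$ is a copy of $\widetilde A_{V_1}$, on which $u\in U=\Hom(V_2,V_1)$ acts by translation by $u(y)$. By linearity, assume that the restriction of our function to this fibre is the characteristic function of a coset of a compact open subgroup $K=(V_1\otimes\co_p)\times K'$. Its $K$-equivariant cycle class is the class of a point on $\widetilde A_{V_1}/K$. In $H^h(V_1\otimes\co_p,R)$ this is $\mathrm{vol}(K')$ times the class of a point on $A_{V_1}$. Pulling back along $u\mapsto u(y_p)$ and integrating gives $\Nm(y_p)^{N_1}\mathrm{vol}(K')$. This is the asserted formula.

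Finally, consider the exact sequence $0\to\cS^{00}_U\to\cS^0_U\to R\to0$. It shows that in both cases the difference of the two sides comes from $H^*(H_M,R(\delta))$. Let $\varpi$ generate $\ft$ in $\co[1/Q]$. The central element $(1,\varpi)$ of $H_M$ acts on $R(\delta)$ by $t^{N_1N_2}$. Hence $t^{N_1N_2}-1$ kills this cohomology.
\end{proof}

\subsection{Rank one}

\begin{lemma}\label{tate}
Let $q\in Q$. The map $\ev:H^i(F_q^\times,\cS(F_q))\to H^i(F_q^\times,R)$ is injective for all $i$ and bijective for $i\geq1$. On $H^1$ it coincides with the map induced by integration over $F_q$.
\end{lemma}
\begin{proof}
We have $R\Gamma(F_q^\times,\cS(F_q^\times))=R[-1]$, generated by the coboundary of $1_{\co_q}$. This gives the first assertion. The class with value $-\lambda$ is the coboundary of the function $\lambda1_{\co_q}$, that is
\[g\mapsto(\lambda-\lambda(g))1_{g\co_q}-\lambda1_{\co_q}.\]
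Every ball $g\co_q$ has volume $1$. The integral of $\lambda$ over any $g\co_q^\times$ is zero, because $\Nm q=1$ in $R$ and $p$ is odd. So the integral of the cocycle is $-\lambda(g)$.
\end{proof}

Let $\phi_q\in H^1(F_q^\times,\cS(F_q))[\ep]$ be the class with $\ev(\phi_q)=\lambda_q$, and put $\phi_Q=\prod_q\phi_q$. In rank $N$ put
\[\phi_\ft^{(N)}=t^N1_{V\otimes\co_\ft}-1_{V\otimes\ft^{-1}\co_\ft}.\]
This function has integral zero and value $t^N-1$ at the origin.

Take $V=\co$. The group $E_Q\times\Pi$ is free abelian of rank $2r-1+m$. It is oriented by the trace and the order of the $\pi_i$, and its elements have norm $1$ in $R$. For an invariant function $f\in\cS(F\otimes\bq_p)$ with $f(0)=0$ put
\[\mu(f)=\int_{E_Q\times\Pi}\Eis_\co\bigl(f\otimes\phi_Q\otimes\phi_\ft^{(1)}\bigr).\]

\begin{definition}[The measure]
Let $\chi=\Nm^{-1}[\Nm]:\co_p^\times\to\Lambda^\times$. Put
\[\theta=\lim\mu(\chi1_{\co_p^\times})\in\Lambda[\ep],\qquad\Theta_n=\lim\mu(\Nm^{n-1}1_{\co_p})\in\bz_p[\ep]\quad(n\geq2).\]
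\end{definition}

The functional $\mu$ is invariant under $E_{pQ}$, since all the classes involved extend to this larger abelian group. By Prop.~\ref{primes} a), each $\fp_i$ has a generator in $\co[1/Q]$ which lies in $E_{pQ}$. Hence $\mu(\Nm^{n-1}1_{\mathfrak a\co_p})=\Nm\mathfrak a^{n-1}\mu(\Nm^{n-1}1_{\co_p})$ for $\mathfrak a\mid p$. Inclusion and exclusion gives
\begin{equation}\label{euler}\theta(n)=\Eul(n)\,\Theta_n.\end{equation}

\begin{prop}[The trivial zero]\label{trivialzero}
We have $\theta=\tau^{s-1}\theta^*$ with $\theta^*\in\Lambda[\ep]$, and $\theta^*(1)$ is unimodular.
\end{prop}
\begin{proof}
The element $\tau$ is a unit on all branches but $\Lambda_1=\bz_p[[\tau]]$, so we work on that branch. We compute modulo $(p^i,\tau^i)$, with $k$ large compared to $i$, and then let $i\to\infty$.

We have $\chi=\prod_j\chi_j$, where $\chi_j=(1-\tau)^{\log_j}$ is a character of $F_{\fp_j}^\times$. The product $\chi$ is trivial on $\widetilde E=E_{pQ}\times\Pi$. Let $F_{\fp_j}^\times$ act on functions by $(gf)(x)=\chi_j(g)f(g^{-1}x)$. Let $1_j$ be the characteristic function of $\co_{\fp_j}$, and define cocycles
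\[z_j=d(\chi_j1_j),\qquad z_j'=d\Bigl(\frac{\chi_j-1}{\tau}1_j\Bigr).\]
The first has values in $\cS(F_{\fp_j}^\times)$ and the second in $\cS(F_{\fp_j})$. They satisfy
\[z_j=\tau z_j'+d1_j,\qquad\ev(z_j')\equiv\log_j\bmod\tau.\]

The valuations identify $\widetilde E/(E_Q\times\Pi)$ with $\bz^s$. The class $z_1\cdots z_s$ is the image of a generator of $H^s(\bz^s,\bz[\bz^s])$ under $1\mapsto\chi1_{\co_p^\times}$. Omitting $\phi_Q\otimes\phi_\ft^{(1)}$ from the notation, we get
\[\theta=\pm\int_{\widetilde E}\Eis(z_1\cdots z_s)=\pm\tau^{s-1}\int_{\widetilde E}\Eis(z_1z_2'\cdots z_s').\]
The second equality holds because $\ev(z_1)=0$, so that $\Eis(z_1\cdot)$ is a cocycle. This defines $\theta^*$.

Modulo $\tau$ we have $z_1=d1_1$. Using $d\Eis=\eu\cdot\ev$ we find
\[\theta^*(1)=\pm(t-1)\int_{\widetilde E}\eu\cdot\log_2\cdots\log_s\cdot\prod_q\lambda_q.\]
The classes $c_{1,\fl_i}$ vanish on a free abelian group, so $\eu=\pm\prod_ib_{\fl_i}\alpha_i$ by Lemma \ref{eulerclass}. The integral is thus the determinant of the functionals in Prop.~\ref{primes} c)(iii). It is nonzero modulo $p$, and $t-1$ is a unit.
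\end{proof}

\subsection{Stokes' formula}
Let $N\geq2$ and $V=\co^N$. We first lift the Steinberg class to a class with values in Schwartz functions.

\begin{lemma}\label{lift}
There are a nonzero integer $c$ independent of $k$ and a class $\phi\in\bH^0(\cS(V_Q))[\ep]$ with $\ev(\phi)=c\nu_N$. For the stabilizer of the hyperplane $V_1=\co^{N-1}$ it satisfies
\[\textstyle\int_{V_1}\phi_M\approx\pm\,cN^m\,\nu_{N-1}\otimes\phi_Q.\]
\end{lemma}
\begin{proof}
Taking external products, we may assume $Q=\{q\}$. The kernel $\cS(V_q\smallsetminus0)$ of $\ev$ is parabolically induced from the module $\cS(F_q^\times)$ for $M'=\GL_1\times\GL_{N-1}$. By Frobenius reciprocity, the obstruction to lifting $\nu_N$ is the obstruction to lifting $(\nu_N)_{M'}$ along $\ev:\cS(F_q)\to R$. Prop.~\ref{steinberg} a) and b) give $(\nu_N)_{M'}\approx\pm N\,\lambda_q\otimes\nu_{N-1}$, and $\lambda_q$ lifts by Lemma \ref{tate}. So $c$ and $\phi$ exist.

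Let $f_i:\cS(V_q)\to\cS(F_q)$ be restriction to $F_q^i$ followed by integration over $F_q^{i-1}$. These maps factor through the Jacquet module for $B$. They satisfy $\ev\circ f_1=\ev$ and $\ev\circ f_{i+1}=\int\circ f_i$. Suppose that $\ev(f_i\phi_T)=cN!\xi$, as is true for $i=1$. By Lemma \ref{tate} and the K\"unneth formula, $f_i\phi_T$ is then obtained from $cN!\xi$ by replacing the $i$-th factor with $\phi_q$. By the same lemma its integral is again $cN!\xi$. Induction determines $f_N\phi_T$. Now apply Prop.~\ref{steinberg} a) to $M$.
\end{proof}

\begin{theorem}\label{stokes}
For $N\geq2$ we have $I_N=\pm\,t^{2N-2}(t-1)^{-1}\,\Theta_N\,I_{N-1}$.
\end{theorem}
\begin{proof}
We work equivariantly for $G\times\Pi$. The group $\Pi$ acts trivially on the $X_J$, and it acts on $\cS(V_Q)$ through the centre of $G$. Since the centre acts trivially on the Steinberg module, $\phi$ is equivariant. Write $\bH_\Pi$ for the equivariant groups, and $\tr_\Pi$ for the trace followed by integration over $\Pi$. Put
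\[\psi=x^{(N-1)}\phi\in\bH_\Pi^{d'}\bigl(\cS(V_Q)\otimes\widehat\cC\bigr),\qquad d'=r(N-1)^2-1,\]
where $x^{(N-1)}$ is formed from the Chern classes of $V$. We compute
\[\mathcal I=(t^N-1)\tr_\Pi\bigl(\eu_\ell\cdot\ev(\psi)\bigr)\]
in two ways.

Expand $\eu_\ell$ by Lemma \ref{eulerclass}. By (C2) and Lemma \ref{degree}, every term containing some $c_{j,\fl_i}$ contributes $\approx0$. The remaining term is $\pm\prod_ix_N^{b_{\fl_i}}\alpha_i$. Hence
\begin{equation}\label{interior}\mathcal I\approx\pm\,c\,(t^N-1)\tr\bigl(x^{(N)}\nu_N\bigr).\end{equation}

For the second computation let $\mathcal K$ be the cone of $\widehat\cC\to\cC$. It is the cohomology of a complex of sheaves supported on the boundary. The cochain $\Eis_V(1_{V\otimes\co_p}\otimes-\otimes\phi_\ft^{(N)})$ defines a map
\[\mathcal E:\cS(V_Q)\to\mathcal K[2rN-1]\quad\text{with}\quad\partial\mathcal E=(t^N-1)\eu_\ell\cdot\ev.\]
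Thus $\mathcal I=\tr_\Pi\partial(\mathcal E\psi)$.

Let $Z$ be the union of the boundary strata whose type is neither $(N-1,1)$ nor $(1,N-1)$. It is empty for $N=2$. By \eqref{strata} its dimension is $3r-3$ for $N=3$ and $r(N-2)^2+4r-2$ for $N\geq4$. In all cases $\dim Z+r<d'$. By \eqref{vanish}, $\psi$ lifts to a class $\widetilde\psi$ with compact support in the complement of $Z$.

Over each remaining boundary stratum, the Borel--Serre boundary is a bundle of tori of dimension $h=2r(N-1)$. In the tower, the cochains of the stratum of $P=MU$ are parabolically induced from those for $M$. Frobenius reciprocity and Stokes' formula give
\begin{equation}\label{boundary}\mathcal I=\sum_P\pm\tr_{M,\Pi}\Bigl(\bigl(\textstyle\int_{\mathrm{fibre}}\mathcal E\bigr)\,\widetilde\psi_M\Bigr),\end{equation}
where $P$ runs over the $\Gamma$-conjugacy classes of parabolics of the two types. To justify this, note that both sides are obtained by applying a functional to $\mathcal E\widetilde\psi$, which lies in a group of top degree. As in \S\ref{tracesec}, that group is generated by the contribution of a vertex of $\cB$. There the equality of the two functionals is the usual Stokes formula on $X$.

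The lattice $\Gamma\cap U(\co)$ has index $t^{N-1}$ in $U(\co)$, so $\int_{\mathrm{fibre}}\mathcal E=t^{N-1}\CT$. By Prop.~\ref{constant}, only the stabilizers of hyperplanes contribute to \eqref{boundary}, up to $\approx$. By Prop.~\ref{primes} a), their $\Gamma$-classes correspond to the $(t^N-1)/(t-1)$ hyperplanes of $\bF_\ft^N$. They are permuted transitively by $\GL_N(\co[1/Q])$, which preserves $\mathcal E$ and $\psi$.

Take the standard hyperplane, for which $\Gamma_M=\Gamma_{N-1}\times E_Q$. The class given by Prop.~\ref{constant} is pulled back from the factor $\GL_1$. So it extends over the closure of the stratum, and we may replace $\widetilde\psi$ by $\psi$. In particular all hyperplanes contribute equally. We have $\int_{V_1}\phi_\ft^{(N)}=t^{N-1}\phi_\ft^{(1)}$. By Lemma \ref{lift}, the integrand in \eqref{boundary} is then
\[\approx\pm\,cN^mt^{2N-2}\;x^{(N-1)}\nu_{N-1}\cdot\Eis_\co\bigl(\Nm^{N-1}1_{\co_p}\otimes\phi_Q\otimes\phi_\ft^{(1)}\bigr).\]
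The last factor has top degree on $E_Q\times\Pi$. By Whitney's formula we may therefore replace the Chern classes of $V$ by those of $V_1$. It follows that
\[\mathcal I\approx\pm\,\frac{t^N-1}{t-1}\,cN^mt^{2N-2}\,\mu(\Nm^{N-1}1_{\co_p})\,\tr\bigl(x^{(N-1)}\nu_{N-1}\bigr).\]
Compare this with \eqref{interior}, pass to the limit, and divide by $c\,(t^N-1)N!^m$.
\end{proof}

\section{Special values of Zeta functions}\label{zeta}
Call a function on the integers $n\geq2$ an \emph{Iwasawa unit} if it has the form $n\mapsto v(n)$ with $v\in\Lambda^\times$. Such a $v$ is unique. For any number field, define $u_F$ by $z_{F,n}=u_F(n)z^0(n)$, with $z^0$ a basis of $\Delta_F$. We use the following known result.

\subsection{Totally imaginary fields}\label{imaginary}

\begin{theorem}[{\cite[\S\S3--5]{HK}, \cite{BG}}]\label{abelian}
If $F/\bq$ is abelian, then $u_F$ is an Iwasawa unit.
\end{theorem}

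This is the main conjecture for Dirichlet characters, together with the interpolation property of the Kubota--Leopoldt function and the identification of twisted cyclotomic units with Beilinson's elements \cite{HW}.

\begin{proof}[Proof of Theorem \ref{main} a)]
By Theorem \ref{abelian} we may assume $r\geq2$ and apply Theorem \ref{three}. By part c), $I_{p-1}$ is a unit times $I_1\,\theta(2)\cdots\theta(p-1)$. By part b), each of these factors is unimodular. With part d) this shows that $\theta^*$ is unimodular on every branch.

Parts a) and c) give
\begin{equation}\label{final}\frac{t^{n-1}}{t-1}\,\theta^*(n)=c_n'\,u_F(n)\,D(n)\qquad(n\geq2),\end{equation}
where $c_n'\in\bq^\times$ depends only on $n,r,m$. On each branch, choose a monomial whose coefficient in $D$ is a unit. Comparing these coefficients in \eqref{final} yields $v\in\Lambda$ with $v(n)=c_n'u_F(n)$. Then $vD$ is a unit multiple of $\theta^*$, because this holds at infinitely many points on each branch. Since $\theta^*$ is unimodular, $v$ is a unit.

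It remains to remove the constants $c_n'$. Choose a totally imaginary abelian field $F_0$ of degree $2r$ in which $p$ is unramified. Take $m$ large enough for both $F$ and $F_0$. We have just shown that $c_n'u_{F_0}(n)$ is an Iwasawa unit, and $u_{F_0}$ is one by Theorem \ref{abelian}. Hence $c_n'$ is an Iwasawa unit, and so is $u_F$. Multiplying $z^0$ by this unit gives $z_F$.
\end{proof}

\subsection{Fields with real places}\label{real}
Let $\Psi_F$ be the permutation character of $\Gal(\overline\bq/\bq)$ on $\Hom(F,\bc)$.

\begin{lemma}\label{induction}
Suppose that $F$ has $r_1$ real places and that $p$ is unramified in $F$. For some $a\geq0$, the character $2^a(\Psi_F-r_1\Psi_\bq)$ is an integral linear combination of characters $\Psi_K$, with $K$ totally imaginary and unramified at $p$.
\end{lemma}
\begin{proof}
Put $\Psi=\Psi_F-r_1\Psi_\bq$. Then $\Psi(\mathsf c)=0$ for complex conjugation $\mathsf c$. Let $M_0\supset F$ be totally imaginary, Galois over $\bq$, and unramified at $p$. Put $M_0^+=M_0\cap\br$. Choose a negative $\alpha\in M_0^+$ which is $1$ modulo $p$ and is positive under all other real embeddings. The Galois closure $M$ of $M_0(\sqrt\alpha)$ is unramified at $p$.

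Suppose $g\in\Gal(M/\bq)$ commutes with $\mathsf c$. Then $g|_{M_0^+}$ is a real embedding and $g\sqrt\alpha$ is purely imaginary. So $g$ fixes $M_0^+$. Thus the centralizer of $\mathsf c$ acts on $M_0$ through $\langle\mathsf c\rangle$.

Let $l$ be an odd prime. By Solomon's theorem \cite[Thm.~8.10]{Is}, some multiple $e\cdot\mathbf 1$ with $l\nmid e$ is an integral combination of characters $\Ind_H\mathbf 1$, where each $H$ has a cyclic normal subgroup of $l$-power index. So $e\Psi$ is a combination of the $\Ind_H(\Psi|_H)$. If $H$ contains no conjugate of $\mathsf c$, this character has the required form. Otherwise we may assume $\mathsf c\in H$. Then $\mathsf c$ is the only involution of $H$, so it is central. Hence $H$ acts on $M_0$ through $\langle\mathsf c\rangle$, with kernel $H_0$ say. As $\Psi(\mathsf c)=0$, the restriction $\Psi|_H$ is an integral multiple of $\Ind_{H_0}^H\mathbf 1$. The fixed field of $H_0$ contains $M_0$, so it is totally imaginary.

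The order of $\Psi$ modulo the span of the $\Psi_K$ is therefore finite and prime to every odd $l$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} b)]
The module $\Delta_F$ and the elements $z_{F,n}$ are defined in the same way for finite products of number fields. They are multiplicative up to signs which depend only on the parity of $n$, and such signs are Iwasawa units.

Suppose two such algebras $B$ and $B'$ have the same permutation character. An isogeny of the permutation lattices induces an isomorphism $\Delta_B[1/p]\simeq\Delta_{B'}[1/p]$. It sends $z_{B,n}$ to $z_{B',n}$, since regulators and $L$-functions depend only on the Artin motive. By Tate's Euler characteristic formula it maps $\Delta_B(n)$ onto $\Delta_{B'}(n)$; see \cite[\S1.2]{HK}. A unit of $\Lambda_j[1/p]$ with a value in $\bz_p^\times$ is a unit of $\Lambda_j$. So the isomorphism maps $\Delta_B$ onto $\Delta_{B'}$, and $u_B/u_{B'}$ is an Iwasawa unit.

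Apply this to the relation in Lemma \ref{induction}, and use part a) together with Theorem \ref{abelian} for $\bq$. We find $v\in\Lambda^\times$ with $u_F(n)^{2^a}=v(n)$ for all $n\geq2$. In particular $u_F(n)\in\bz_p^\times$, and the residue of $v$ on each branch is a $2^a$-th power. Since $p$ is odd, Hensel's lemma gives $v=v_1^{2^a}$ with $v_1\in\Lambda^\times$. The basis $z_F=v_1z^0$ then satisfies $(z_F(n)/z_{F,n})^{2^a}=1$.
\end{proof}

\end{document}
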